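\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main_assu}{Main Assumption}

\begin{document}

\title{\textbf{The oscillation of an adiabatic piston in a gas of arbitrarily many particles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A piston of mass $M$ separates $N$ ideal gas particles of unit mass in a container in $\R^d$. Wright proved that it follows the periodic motion predicted by Neishtadt and Sinai when $M\to\infty$, provided that $N$ is fixed, $d$ is $2$ or $3$, and the chambers are ergodic billiards. We prove this whenever $N/M\to0$, in every dimension, and for initial distributions of relative entropy $O(N)$. The range of $N$ is optimal. We replace ergodicity by a weaker hypothesis on the pressure, and we prove that every polyhedral container satisfies it. In such containers we also show that the energy is eventually equipartitioned.
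\end{abstract}

\section{Introduction}

A container in $\R^d$ is divided into two chambers by a piston of mass $M$ that slides along a tube. The chambers hold a total of $N$ point particles of unit mass, which ignore one another and bounce elastically off the walls and the piston. If the piston is much heavier than the gas, it hardly moves while a particle crosses its chamber many times, and it should feel only the mean pressure. Sinai~\cite{Sin99} and Neishtadt and Sinai~\cite{NS04} computed the resulting averaged equation. Its solutions oscillate periodically in a potential well created by the two gases.

For fixed $N$ this prediction has been justified. In one dimension, Gorelyshev and Neishtadt~\cite{GN} and Wright~\cite{Wri06} obtained uniform error bounds of order $M^{-1/2}$. In two and three dimensions, Wright~\cite{Wri07} extended Anosov's averaging theorem~\cite{Ano60} to this system. He proved convergence in Liouville probability, assuming that the billiard in each chamber is ergodic for almost every position of the piston.

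The adiabatic piston problem of physics concerns large $N$, with the two gases prepared at different temperatures and pressures. Kinetic theory and simulations indicate oscillations whose damping is weak when $N/M$ is small~\cite{GPL02}. The rigorous results of Chernov, Lebowitz and Sinai~\cite{CLS02} concern the opposite regime $M\sim N^{2/3}$, on a time interval in which each particle hits the piston at most twice. We know of no earlier derivation of the periodic oscillation in which $N$ grows.

We strengthen Wright's theorem in three ways.
\begin{itemize}
\item The number of particles is arbitrary, subject to $N/M\to0$, and this condition cannot be relaxed. The exceptional set has equilibrium probability at most $e^{-KN}$ for any prescribed $K$, so the result applies to gases far from equilibrium.
\item The dimension is arbitrary, and ergodicity is replaced by the requirement that a particle exert the expected mean pressure on a fixed piston.
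\item This requirement holds in every polyhedral container, ergodic or not. For these containers the theorem has no dynamical hypothesis.
\end{itemize}
We obtain no rate of convergence, so the problem of the size of the deviations raised in~\cite{Wri07} remains open. Some hypothesis on curved containers is needed, but we do not claim that ours is necessary.

The use of time blocks together with an invariant measure comes from~\cite{Wri07}, where it is credited to Dolgopyat; see~\cite{Kif04} for general averaging criteria in smooth systems. Combining an exponential estimate in equilibrium with the entropy inequality is a standard method for hydrodynamic limits~\cite{KL99}.

For polyhedra we show that every invariant function of the billiard flow depends only on the velocity. For rational polygons this follows from the theorem of Kerckhoff, Masur and Smillie~\cite{KMS86}. For irrational triangles it was recently proved in the OpenAI preprints~\cite{OA1,OA2}, which build on Forni and Moll~\cite{FM25}, and we claim no novelty for the planar statement. Two ideas from those preprints are used here. One is to bound the gradient of each velocity mode by means of the derivative along the flow. The other is to smooth at scale $1/L$ and discard orbits that pass within about $1/L$ of a singularity in time about $L$. We add an inequality valid in all dimensions and a logarithmic cutoff that shortens the argument.

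Section~\ref{sct:heuristic} explains the scaling, and Section~\ref{sct:results} states the results. The averaging theorem is proved in Sections~\ref{sct:prep} and~\ref{sct:proof}. Polyhedra are treated in Section~\ref{sct:poly}.

\section{Physical motivation}\label{sct:heuristic}

Keep the container fixed and let the particles have speeds of order one. The force on the piston is then of order $N$, and its acceleration is of order $N/M$. Writing $Q$ and $V$ for its position and velocity, we are led to set
\[
 \eps=\sqrt{N/M},\qquad W=V/\eps,\qquad \tau=\eps t .
\]
During a unit of the slow time $\tau$, a typical particle hits the piston about $1/\eps$ times. Thus averaging is plausible exactly when $\eps$ is small, whatever the value of $N$.

Suppose that the walls of a chamber $\D_i$ share a particle's energy $E$ equally among $k$ directions, one of which is normal to the piston. If the piston has area $\ell$, the particle exerts on it the mean force $2E\ell/(k\abs{\D_i})$. Equating the loss of energy with the work done shows that $E\abs{\D_i}^{2/k}$ should stay constant. In an ergodic chamber $k=d$, while in a rectangular box $k=1$.

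Two difficulties appear for large $N$. First, some particles will always graze the piston or sample their chamber badly. We cannot stop the process when this happens, so we bound the influence of an arbitrary particle and then count the bad ones. Second, two gases at different temperatures have exponentially small probability in equilibrium. An exceptional set can be neglected only if it is smaller still.

\section{Statement of the main results}\label{sct:results}

\subsection{The model}

Let $d\ge2$, let $\e$ be the first coordinate vector of $\R^d$, and write $q^\perp=q\cdot\e$ and $v^\perp=v\cdot\e$. The container $\D$ is a compact domain with piecewise $C^2$ boundary. It is the union of a tube $[0,1]\times\mathcal P$ and two disjoint, possibly empty, end regions, which meet the tube only in $\{0\}\times\mathcal P$ and $\{1\}\times\mathcal P$ respectively. A piston at $Q\in(0,1)$ cuts $\D$ into a left chamber $\D_1(Q)$ and a right chamber $\D_2(Q)$, whose interiors we assume connected. If $\ell$ is the area of $\mathcal P$, their volumes satisfy
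\[
 \frac{d}{dQ}\abs{\D_i(Q)}=\sigma_i\ell,\qquad \sigma_1=1,\quad\sigma_2=-1 .
\]
A \emph{polyhedron} is a finite union of compact convex polytopes of full dimension. We call $\D$ \emph{polyhedral} if $\mathcal P$ and the end regions are polyhedra.

Chamber $i$ contains $n_i\ge1$ particles, with positions $q_{i,j}$ and velocities $v_{i,j}$, and $N=n_1+n_2$. All collisions are elastic, and the piston is reflected at $Q=0$ and $Q=1$. In the coordinates $(\sqrt M Q,q_{i,j})$ the system is a billiard in $\R^{dN+1}$. We use the standard facts that a billiard flow preserves Liouville measure, and that almost every orbit has finitely many collisions in bounded time intervals, all transversal and at smooth boundary points~\cite[Chapter~6]{CFS82}. Other orbits are ignored. We denote the orbit of the system by $z(t)$, with right-continuous velocities.

Let $P$ be the invariant probability measure with density proportional to
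\[
 \exp\Bigl(-\tfrac12MV^2-\tfrac12\sum_{i,j}\abs{v_{i,j}}^2\Bigr).
\]
Given $Q$, the particles are independent under $P$. Those in chamber $i$ have the law $\gamma^i_Q$, which is uniform in position and standard Gaussian in velocity.

Let $\Lambda_i$ be the smallest subspace of $\R^d$ that contains $\e$ and is such that every normal to $\partial\D_i(Q)$ lies in $\Lambda_i$ or in $\Lambda_i^\perp$. It does not depend on $Q$. Let $k_i$ be its dimension and $\Pi_i$ the orthogonal projection onto it. No collision changes $\abs{v-\Pi_iv}$, so the relevant energies are
\[
 E_{i,j}=\tfrac12\abs{\Pi_iv_{i,j}}^2,\qquad E_i=\frac1N\sum_{j=1}^{n_i}E_{i,j}.
\]
Unless the normals split into two orthogonal families, $k_i=d$ and $E_{i,j}$ is the whole kinetic energy of the particle.

Now freeze the piston at $Q$, and let $I^0(t)$ be the momentum it receives up to time $t$ from one particle that starts at $(q,v)$ in chamber $i$. We call $Q$ \emph{good} if, for $i=1,2$ and almost every $(q,v)$,
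\begin{equation}\label{eq:pressure}
 \lim_{t\to\infty}\frac{I^0(t)}{t}=p_i(Q,v):=\frac{\ell\abs{\Pi_iv}^2}{k_i\abs{\D_i(Q)}} .
\end{equation}

\begin{main_assu}
Almost every $Q\in(0,1)$ is good.
\end{main_assu}

If both chambers are ergodic at $Q$, then $k_1=k_2=d$ and $Q$ is good (Section~\ref{sct:momentum}). So this assumption is implied by that of~\cite{Wri07}.

\subsection{The averaged equation}

The slow variables are $h=(Q,W,E_{i,j})$, measured in the norm
\[
 \abs{h}=\abs Q+\abs W+\frac1N\sum_{i,j}\abs{E_{i,j}} .
\]
Let $\bar h(\tau)$ be the solution, with $\bar h(0)=h(0)$, of
\begin{equation}\label{eq:avg}
 \frac{dQ}{d\tau}=W,\qquad
 \frac{dW}{d\tau}=\sum_{i=1}^2\frac{2\sigma_i\ell E_i}{k_i\abs{\D_i(Q)}},\qquad
 \frac{dE_{i,j}}{d\tau}=-\frac{2\sigma_i\ell WE_{i,j}}{k_i\abs{\D_i(Q)}} .
\end{equation}
For $k_1=k_2=d$ this is the equation of Neishtadt and Sinai. By a \emph{state} we mean a point $m=(Q,W,E_1,E_2)$ of $(0,1)\times\R\times(0,\infty)^2$. Its potential is the strictly convex function
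\[
 U_m(x)=\sum_{i=1}^2E_i\left(\frac{\abs{\D_i(Q)}}{\abs{\D_i(x)}}\right)^{2/k_i}.
\]
Equation~\eqref{eq:avg} says that each $\bar E_{i,j}\abs{\D_i(\bar Q)}^{2/k_i}$ is constant and that $\bar Q''=-U_{m(0)}'(\bar Q)$. Hence $\bar Q$ is periodic unless it reaches an end of the tube.

The \emph{turning points} of $m$ are the $x\in(0,1)$ with $U_m(x)=\frac12W^2+E_1+E_2$. We call $m$ \emph{regular} if its turning points are good. If every $Q$ is good, every state is regular. Under the Main Assumption almost every state is regular. Indeed, in the coordinates $(Q,\frac12W^2,E_1,E_2)$, the other states lie in the image of a null set under the smooth map $(x,Q,E_1,E_2)\mapsto(Q,U_m(x)-E_1-E_2,E_1,E_2)$.

\subsection{The main results}

Fix $a\in(0,\frac12)$ and $T>0$, and define
\begin{gather*}
 T_\eps=\inf\{\tau\ge0:\ \bar Q(\tau)\notin[a,1-a]\ \text{ or }\ Q(\tau/\eps)\notin[a,1-a]\},\\
 \Delta=\sup_{0\le\tau\le T\wedge T_\eps}\abs{h(\tau/\eps)-\bar h(\tau)} .
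\end{gather*}
If $\bar Q$ stays in $[a+\delta,1-a-\delta]$ and $\Delta<\delta$, then $T_\eps\ge T$, so the stopping time plays no role. Fix also a continuous function $\Phi\ge0$ with $\Phi(s)/s^2\to\infty$ as $s\to\infty$. It serves to prevent a few particles from carrying most of the energy.

\begin{thm}\label{thm:main}
Suppose that the Main Assumption holds, and let $\mathcal V$ be a compact set of regular states. For all $\delta,K>0$ there is $\eps_0>0$ such that, for all $n_1,n_2\ge1$ and all $M$ with $\eps=\sqrt{N/M}\le\eps_0$,
\[
 P\Bigl(\dist(m(0),\mathcal V)\le\eps_0,\ \ \frac1N\sum_{i,j}\Phi(\abs{v_{i,j}(0)})\le1,\ \ \Delta\ge\delta\Bigr)\le e^{-KN}.
\]
\end{thm}

\begin{cor}\label{cor:entropy}
Suppose that the Main Assumption holds. Consider a sequence of systems with $N/M\to0$, and initial distributions $\mu$ such that
\begin{itemize}
\item[\emph{(i)}] the relative entropy $H(\mu|P)$ is $O(N)$;
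\item[\emph{(ii)}] the expectation of $N^{-1}\sum_{i,j}\Phi(\abs{v_{i,j}})$ is bounded;
\item[\emph{(iii)}] $m(0)$ converges in law to a distribution carried by the regular states.
\end{itemize}
Then $\Delta\to0$ in probability.
\end{cor}

When $N$ is fixed, $P$ does not depend on $M$ in the coordinates $(Q,W,q_{i,j},v_{i,j})$. Normalized Liouville measure on a bounded band of energies then satisfies (i)--(iii), and we recover Theorem~1 of~\cite{Wri07}.

For an example with $N\to\infty$, let $n_1/N$ tend to a limit in $(0,1)$, and let $(Q,W)$ be uniform in a square of side $1/N$ about $(Q_0,0)$. Given $Q$, let the particles be independent, uniform in their chambers, and Maxwellian with temperatures $\theta_1$ and $\theta_2$. Then (i) and (ii) hold, and so does (iii) if the limiting state is regular. This is the classical adiabatic piston problem, with a small uncertainty in the initial data of the piston.

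\begin{prop}\label{prop:sharp}
Let $n_1=n_2$ and $M\to\infty$, with $N/M$ bounded away from zero. Let $m_0=(Q_0,W_0,E_{1}^0,E_{2}^0)$ be a regular state with $a<Q_0<1-a$ and $U'_{m_0}(Q_0)\ne0$. Then there are initial distributions satisfying \emph{(i)--(iii)}, with $m(0)\to m_0$, and a constant $c>0$, such that $\sup_{\tau\le T\wedge T_\eps}\abs{W(\tau/\eps)-\bar W(\tau)}\ge c$ with probability tending to one.
\end{prop}

Thus the condition $N/M\to0$ is optimal. The Main Assumption cannot simply be dropped either. If the tube is the stem of a mushroom~\cite{Bun01}, a set of orbits of positive measure never leaves the cap, and their energies do not change as~\eqref{eq:avg} requires. For flat walls, however, no assumption is needed.

\begin{thm}\label{thm:poly}
If $\D$ is polyhedral, then every $Q\in(0,1)$ is good. Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:entropy} hold for every polyhedral container, and all states are regular.
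\end{thm}

For example, a polygonal chamber has $k_i=2$ as soon as one side is oblique to the tube. This includes rational polygons, which are never ergodic. The same method shows what becomes of the oscillating system in the end.

\begin{thm}\label{thm:equil}
Let $\D$ be polyhedral, and fix $n_1,n_2\ge1$ and $M\ge3$. Put $\mathcal H=\frac12MV^2+\sum E_{i,j}$ and $k_*=1+k_1n_1+k_2n_2$. For almost every initial condition, the time averages of $\frac12MV^2$ and $E_{i,j}$ are $\mathcal H/k_*$ and $k_i\mathcal H/k_*$, and $Q(t)$ is equidistributed with density proportional to $\abs{\D_1(Q)}^{n_1}\abs{\D_2(Q)}^{n_2}$. If $k_1=k_2=d$, the flow is ergodic on every surface of positive energy.
\end{thm}

\section{Preparatory material concerning one gas particle}\label{sct:prep}

We write the arguments for a particle on the left and drop its indices. The right side is symmetric. Constants $C$ never depend on $N$ or $M$.

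\subsection{The momentum given to the piston}\label{sct:momentum}

Let $I(t)$ be the sum of $\abs{v^{\perp+}-v^{\perp-}}$ over the collisions of the particle with the piston in $(0,t]$. Choose a smooth nondecreasing function $\psi$ that equals $0$ on $(-\infty,a/4]$ and $1$ on $[a/2,\infty)$. Write $\psi(q)=\psi(q^\perp)$ and $\psi'(q)=\psi'(q^\perp)$ inside the tube, and set both to zero elsewhere in the chamber.

Suppose that $Q$ stays in $[a,1-a]$. Collisions with fixed walls do not change $\psi(q)v^\perp$, because the sides of the tube are parallel to $\e$. A collision with the piston lowers it by the jump of $I$. Therefore, however the piston moves,
\begin{equation}\label{eq:virial}
 I(t)-I(s)=\int_s^t\psi'(q)(v^\perp)^2\,dt'-\Bigl[\psi(q)v^\perp\Bigr]_s^t .
\end{equation}
In particular,
\begin{equation}\label{eq:Ibound}
 I(t)-I(s)\le C\int_s^t\abs v^2dt'+\abs{v(s)}+\abs{v(t)} .
\end{equation}

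For a frozen piston, \eqref{eq:virial} shows that the limit in~\eqref{eq:pressure} is the time average of $\psi'(q)(v^\perp)^2$. Note that $\int\psi'(q)\,dq=\ell$. If the chamber is ergodic, the limit is therefore $\ell\abs v^2/(d\abs{\D_1(Q)})$. Moreover $\Lambda_1=\R^d$ in that case, since $\abs{\Pi_1v}$ is invariant. So~\eqref{eq:pressure} holds in ergodic chambers.

\subsection{\textit{A priori} estimates}

An elastic collision with the piston conserves momentum and satisfies
\begin{equation}\label{eq:collision}
 v^{\perp+}+v^{\perp-}=V^++V^- .
\end{equation}
Let $\tilde W(t)$ be the mean of the two one-sided limits of $W$ at $t$. While the piston stays away from the ends of the tube, we obtain the exact equations
\begin{equation}\label{eq:exact}
 dQ=\eps W\,dt,\qquad dW=\frac{\eps}{N}\sum_{i,j}\sigma_i\,dI_{i,j},\qquad dE_{i,j}=-\eps\sigma_i\tilde W\,dI_{i,j}.
\end{equation}
The last one holds also for $\frac12\abs{v_{i,j}}^2$. Put $p_{i,j}(t)=p_i(Q(t),v_{i,j}(t))$ and $w_{i,j}=1+\abs{v_{i,j}(0)}^2$.

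\begin{lem}\label{lem:apriori}
Suppose that $W(0)^2+N^{-1}\sum w_{i,j}\le A$, and that $Q\in[a,1-a]$ on $[0,t_*]$, where $t_*\le T/\eps$. If $\eps$ is small enough in terms of $A$ and $a$, then for $0\le s\le t\le t_*$,
\begin{align*}
 \abs{v_{i,j}(t)}^2&\le Cw_{i,j}, & I_{i,j}(t)-I_{i,j}(s)&\le Cw_{i,j}(1+t-s),\\
 \abs{W(t)}&\le C, & \abs{p_{i,j}(t)-p_{i,j}(s)}&\le C\eps w_{i,j}(1+t-s),
\end{align*}
and $\abs{W(t)-W(s)}\le C\eps(1+t-s)$. Here $C$ depends only on $A$, $a$, $T$ and $\D$.
\end{lem}

\begin{proof}
Conservation of energy bounds $W$. By~\eqref{eq:exact} and~\eqref{eq:Ibound},
\[
 \abs{v(t)}^2\le\abs{v(0)}^2+C\eps I(t)\le Cw+C\eps\int_0^t\abs v^2dt'+C\eps\abs{v(t)}^2 .
\]
Absorbing the last term and applying Gronwall's inequality gives $\abs{v(t)}^2\le Cw$. Now~\eqref{eq:Ibound} gives the bound on $I$, and~\eqref{eq:exact} gives the remaining bounds.
\end{proof}

\subsection{Comparison with the frozen billiard}

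Say that the piston is \emph{$\eta$-slow} if $\abs{\dot Q}\le\eta$ and its collisions with the particle satisfy $\abs{v^{\perp+}+v^{\perp-}}\le2\eta$. By~\eqref{eq:collision}, this is true in the full system as long as $\abs V\le\eta$, whatever the other particles do.

Call $(Q,q,v)$ \emph{$L$-transversal} if its frozen orbit has finitely many collisions in $[0,L]$, all transversal and at smooth points of the boundary of the chamber, and none at time $0$ or $L$. For each $Q$, almost every $(q,v)$ has this property.

\begin{lem}\label{lem:stable}
Consider a sequence of trajectories with $\eta$-slow pistons, where $\eta\to0$. If their initial conditions converge to an $L$-transversal point, then $I(L)$ converges to the value of $I^0(L)$ at that point.
\end{lem}

\begin{proof}
We follow the finitely many collisions of the limiting orbit in order. On a compact time interval between collisions, this orbit keeps a positive distance from the boundary. So convergence at the start of such an interval persists throughout it.

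Near a transversal collision with a fixed wall, each trajectory far enough along the sequence hits that wall exactly once. The time of the collision and the outgoing velocity converge.

Near a collision with the piston, the limiting orbit is away from all other walls and has incoming velocity $v^\perp=c>0$. Along the approximating trajectories, $q^\perp-Q$ increases at a rate tending to $c$ until it reaches zero. It then decreases at a rate tending to $c$. Again there is exactly one collision, and its time and the outgoing velocity converge. Summing over the collisions with the piston proves the lemma.
\end{proof}

\begin{lem}\label{lem:good}
Let $S\subset[a,1-a]$ be a compact set of good positions, and let $\delta,\beta>0$. There are $L\ge1$, $\eta>0$, an open set $O\supset S$, and Borel sets $\mathcal G_1,\mathcal G_2$ of triples $(Q,q,v)$ with the following properties.
\begin{itemize}
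\item[\emph{(a)}] For every $Q\in O$, $\gamma^i_Q\{(q,v):(Q,q,v)\notin\mathcal G_i\}\le\beta$.
\item[\emph{(b)}] If a particle in chamber $i$ starts with $(Q,q,v)\in\mathcal G_i$ and the piston is $\eta$-slow on $[0,L]$, then $\abs{I(L)-Lp_i(Q,v)}\le\delta L$.
\end{itemize}
\end{lem}

\begin{proof}
Put
\[
 \omega_L(Q)=\sum_{i=1}^2\int\abs{L^{-1}I^0(L)-p_i(Q,v)}\,d\gamma^i_Q .
\]
By~\eqref{eq:Ibound}, the integrand is at most $C(1+\abs v^2)$ for $L\ge1$. Dominated convergence shows that $\omega_L\to0$ pointwise on $S$. Together with Lemma~\ref{lem:stable}, it also shows that $\omega_L$ is continuous on $S$. Since the frozen flow preserves $p_i$ and $\gamma^i_Q$, we have $\omega_{2L}\le\omega_L$. By Dini's theorem we can choose $L$ so that $\omega_L<\delta\beta$ on $S$.

Fix $Q_0\in S$. By Markov's inequality there are compact sets $K_i$, with $\gamma^i_{Q_0}(K_i)>1-\beta$, of pairs $(q,v)$ that are $L$-transversal at $Q_0$ and satisfy $\abs{I^0(L)-Lp_i}<\delta L$. By Lemma~\ref{lem:stable} and compactness, there are an open interval $J\ni Q_0$ and $\eta>0$ such that (b) holds on $J\times K_i$. After shrinking $J$, we also have $\gamma^i_Q(K_i)>1-\beta$ for all $Q\in J$.

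Cover $S$ by finitely many of these intervals. Let $O$ be their union, let $\mathcal G_i$ be the union of the corresponding sets $J\times K_i$, and take the smallest $\eta$.
\end{proof}

\section{Proof of the averaging theorem}\label{sct:proof}

\subsection{Main steps in the proof of Theorem~\ref{thm:main}}

\paragraph*{Step 1: An exceptional set of small measure.}
Let $\mathcal T$ be the set of points of $[a,1-a]$ that are turning points of some state in $\mathcal V$. It is compact and consists of good positions. Choose compact sets of good positions
\[
 \mathcal T\subset S_1\subset S_2\subset\dots\subset[a,1-a]
\]
whose union has full measure in $[a,1-a]$. For each integer $r\ge1$, put $\lambda_r=r(K+(r+1)\log2)$. Apply Lemma~\ref{lem:good} to $S_r$, with $1/r$ and $e^{-\lambda_r}$ in place of $\delta$ and $\beta$. This gives $L_r$, $\eta_r$, $O_r$ and $\mathcal G_{r,i}$, all independent of $N$ and $M$.

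If $Q\in O_r$, let $B_r(z)$ be the number of particles with $(Q,q_{i,j},v_{i,j})\notin\mathcal G_{r,i}$. Otherwise let $B_r(z)=0$. Since the particles are independent given $Q$,
\[
 \int e^{\lambda_rB_r}\,dP\le(1+e^{-\lambda_r}e^{\lambda_r})^N=2^N .
\]
Set
\[
 \nu_r=\Bigl\lceil\frac{T}{\eps L_r}\Bigr\rceil,\qquad \bar B_r=\frac1{\nu_r}\sum_{k=0}^{\nu_r-1}B_r(z(kL_r)).
\]
Convexity of the exponential and invariance of $P$ give $\int e^{\lambda_r\bar B_r}dP\le2^N$. Hence
\[
 P(\bar B_r>N/r)\le2^Ne^{-\lambda_rN/r}\le2^{-r}e^{-KN}.
\]
So the set $\mathcal E=\bigcup_r\{\bar B_r>N/r\}$ satisfies $P(\mathcal E)\le e^{-KN}$ for all $N$ and $M$. The rest of the proof is deterministic.

\paragraph*{Step 2: Reduction to a sequence of orbits.}
If the theorem fails, there is a sequence of systems and initial conditions outside $\mathcal E$ with
\[
 \eps\to0,\qquad\dist(m(0),\mathcal V)\to0,\qquad\frac1N\sum_{i,j}\Phi(\abs{v_{i,j}(0)})\le1,\qquad\Delta\ge\delta .
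\]
We will show that $\Delta\to0$ along a subsequence, which is a contradiction. All limits below are taken along this sequence, whose index we suppress.

Since $\Delta>0$, we have $Q(0)\in[a,1-a]$. Put $\tilde T=T\wedge T_\eps$ and $t_*=\tilde T/\eps$. Lemma~\ref{lem:apriori} applies with a fixed $A$. Passing to a subsequence, we may assume that $m(0)\to m_0\in\mathcal V$ and $\tilde T\to T_*$. By the Arzel\`a--Ascoli argument, we may also assume that
\[
 (Q,W)\bigl((\tau\wedge\tilde T)/\eps\bigr)\longrightarrow(Q_*,W_*)(\tau)\quad\text{uniformly on }[0,T].
\]
The limit is Lipschitz, and $Q_*'=W_*$ on $[0,T_*]$. Let
\[
 Z=\Bigl\{\tau\in[0,T_*]:Q_*(\tau)\notin\bigcup_rS_r\Bigr\}.
\]
The derivative of a Lipschitz function vanishes almost everywhere on the preimage of a null set. Therefore
\begin{equation}\label{eq:Z}
 W_*=0\quad\text{almost everywhere on }Z.
\end{equation}

\paragraph*{Step 3: Replacing collisions by pressure.}
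For $\alpha=0,1$ define the errors
\[
 R_\alpha=\frac\eps N\sum_{i,j}\,\sup_{t\le t_*}\abs{\int_0^t\tilde W^\alpha\,(dI_{i,j}-p_{i,j}\,ds)},
\]
where a zeroth power means $1$. We claim that
\begin{equation}\label{eq:R}
 \limsup R_\alpha\le C\int_Z\abs{W_*}^\alpha d\tau .
\end{equation}

Fix a large $r$, and write $L=L_r$ and $t_k=kL$. For each block $(t_k,t_{k+1}]$ contained in $[0,t_*]$, put
\[
 Y_k=\frac1{NL}\sum_{i,j}\abs{I_{i,j}(t_{k+1})-I_{i,j}(t_k)-Lp_{i,j}(t_k)} .
\]
By Lemma~\ref{lem:apriori}, each summand is at most $CLw_{i,j}$, so $Y_k\le C$. By the same lemma, replacing $\tilde W$ and $p_{i,j}$ on a block by $W(t_k)$ and $p_{i,j}(t_k)$ contributes $O(\eps^2L^2)$ to $R_\alpha$. There are at most $T/(\eps L)$ blocks, and an incomplete block contributes $O(\eps L)$. Thus
\begin{equation}\label{eq:blocks}
 R_\alpha\le\eps L\sum_k\abs{W(t_k)}^\alpha Y_k+O(\eps L).
\end{equation}

Consider first the blocks with $Q(t_k)\in O_r$. Eventually $\abs V\le C\eps\le\eta_r$. Then Lemma~\ref{lem:good}(b) bounds all but $B_r(z(t_k))$ of the summands in $Y_k$ by $L/r$. We split the other particles according to whether their initial speed exceeds $r^{1/4}$, and obtain
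\[
 Y_k\le\frac1r+C(1+\sqrt r)\,\frac{B_r(z(t_k))}N+C\sup_{s>r^{1/4}}\frac{1+s^2}{\Phi(s)} .
\]
Now $\bar B_r\le N/r$ and $\eps L\nu_r\le T+\eps L$. So the upper limit of the contribution of these blocks to~\eqref{eq:blocks} is at most a number that tends to zero as $r\to\infty$.

On the other blocks we use $Y_k\le C$. As $O_r$ is open and the convergence in Step~2 is uniform, the upper limit of their contribution is at most
\[
 C\int_0^{T_*}1_{\{Q_*\notin O_r\}}\abs{W_*}^\alpha d\tau\le C\int_0^{T_*}1_{\{Q_*\notin S_r\}}\abs{W_*}^\alpha d\tau .
\]
Letting $r\to\infty$ proves~\eqref{eq:R}.

\paragraph*{Step 4: The adiabatic invariants.}
By~\eqref{eq:Z} and~\eqref{eq:R}, $R_1\to0$. The last equation in~\eqref{eq:exact} can be written as
\[
 E_{i,j}(t)=E_{i,j}(0)-\frac2{k_i}\int_0^tE_{i,j}\,\frac{d}{ds}\log\abs{\D_i(Q)}\,ds-\eps\sigma_i\int_0^t\tilde W\,(dI_{i,j}-p_{i,j}\,ds).
\]
The coefficient of $E_{i,j}$ in the first integral is $O(\eps)$, and $t\le T/\eps$. Applying Gronwall's inequality to each particle and summing gives
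\begin{equation}\label{eq:adiabatic}
 \frac1N\sum_{i,j}\,\sup_{t\le t_*}\abs{E_{i,j}(t)-E_{i,j}(0)\left(\frac{\abs{\D_i(Q(0))}}{\abs{\D_i(Q(t))}}\right)^{2/k_i}}\le CR_1\longrightarrow0 .
\end{equation}

\paragraph*{Step 5: The piston does not stall.}
The quantity $\frac12W^2+E_1+E_2$ is exactly conserved. By~\eqref{eq:adiabatic}, $\frac12W_*^2+U_{m_0}(Q_*)$ is therefore constant. So whenever $W_*(\tau)=0$, the point $Q_*(\tau)$ is a turning point of $m_0$. It then lies in $\mathcal T\subset S_1$, and $\tau\notin Z$. Comparing with~\eqref{eq:Z}, we see that $Z$ has measure zero. Now~\eqref{eq:R} gives $R_0\to0$.

By~\eqref{eq:adiabatic}, $N^{-1}\sum\sigma_ip_{i,j}=-U'_{m(0)}(Q)+o(1)$ uniformly on $[0,t_*]$. Hence~\eqref{eq:exact} yields
\[
 W(\tau/\eps)=W(0)-\int_0^\tau U'_{m(0)}\bigl(Q(s/\eps)\bigr)\,ds+o(1)
\]
uniformly for $\tau\le\tilde T$. The functions $U'_{m(0)}$ are uniformly Lipschitz on $[a,1-a]$. By Gronwall's inequality, $Q(\tau/\eps)-\bar Q(\tau)$ and $W(\tau/\eps)-\bar W(\tau)$ tend to zero uniformly for $\tau\le\tilde T$. Together with~\eqref{eq:adiabatic}, this gives $\Delta\to0$, and the theorem is proved.\qed

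\subsection{Initial distributions far from equilibrium}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Let $\kappa,\delta>0$. By (iii) there is a compact set $\mathcal V$ of regular states with limiting probability greater than $1-\kappa$. Then, for every $\eps_0>0$, we eventually have $\mu(\dist(m(0),\mathcal V)>\eps_0)\le\kappa$. By (ii), after dividing $\Phi$ by a constant, we have $N^{-1}\sum\Phi(\abs{v_{i,j}})\le1$ outside a set of $\mu$-measure $\kappa$.

Let $F$ be the event in Theorem~\ref{thm:main}. The entropy inequality~\cite[Appendix~1]{KL99} gives, once $\eps\le\eps_0$,
\[
 \mu(F)\le\frac{H(\mu|P)+\log2}{\log(1/P(F))}\le\frac CK .
\]
Choosing $K=C/\kappa$ yields $\limsup\mu(\Delta\ge\delta)\le3\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Here $N\to\infty$. Take $(Q,W)$ uniform in the square of side $1/N$ about $(Q_0,W_0)$. Place the particles independently and uniformly in $(0,a/2)\times\mathcal P$ and $(1-a/2,1)\times\mathcal P$. Give them independent velocities, uniform in balls about the origin whose radii are chosen so that $E_i\to E_i^0$. The density with respect to $P$ is at most $e^{CN}$, and (i)--(iii) hold.

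Let $\tau_0>0$ be small and independent of $N$. Since $\eps$ is bounded below, no particle can reach the piston before the time $\tau_0/\eps$, and $T\wedge T_\eps\ge\tau_0$. Hence $W(\tau_0/\eps)=W(0)$. On the other hand, $\bar W(\tau_0)-W(0)=-U_{m_0}'(Q_0)\tau_0+O(\tau_0^2)+o(1)$ in probability.
\end{proof}

\section{Polyhedral containers}\label{sct:poly}

\subsection{Time averages of polyhedral billiards}

\begin{thm}\label{thm:billiard}
Let $D\subset\R^d$, $d\ge2$, be a polyhedron with connected interior. Let $\Gamma\subset O(d)$ be the closed group generated by the linear reflections along the normals to $\partial D$, with Haar probability measure $dA$. If $f$ is bounded and measurable on $D\times S^{d-1}$, then for almost every $(q,v)$ its time average along the billiard orbit of $(q,v)$ is
\[
 \frac1{\abs D}\int_D\int_\Gamma f(x,Av)\,dA\,dx .
\]
\end{thm}

The displayed expression is the orthogonal projection of $f$ onto the $\Gamma$-invariant functions of $v$, all of which are invariant under the flow. By Birkhoff's theorem, it suffices to show that there are no other bounded invariant functions.

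We first unfold the billiard. The boundary of $D$ lies in finitely many hyperplanes, those of the facets of its constituent polytopes. Let $\Sigma$ be the set of points of $D$ that lie in at least two of them. Near a point of $\partial D\setminus\Sigma$, the set $D$ is a half-space. Gluing two copies of $D\setminus\Sigma$ along $\partial D\setminus\Sigma$ therefore produces a flat Riemannian manifold $\mathcal X$, whose geodesic flow covers the billiard flow.

For $x\in\mathcal X$, let $r(x)$ be the Euclidean distance from the corresponding point of $D$ to $\Sigma$. The function $r$ is $1$-Lipschitz, and the sets $\{r\ge s\}$ are compact for $s>0$. The map $\exp_x$ is a local isometry on the open ball of radius $r(x)$. Since $\Sigma$ has codimension two,
\begin{equation}\label{eq:codim}
 \operatorname{vol}\{r<s\}\le Cs^2 .
\end{equation}

We give $T\mathcal X$ the product of volume and standard Gaussian measure, and write $\norm\cdot$ for the $L^2$ norm. Functions on the unit tangent bundle are extended to be homogeneous of degree zero in $v$. In a Euclidean chart, let $\nabla$ be the gradient in $x$ at fixed $v$, and let $X=v\cdot\nabla$. Let $g_n$ be the projection of $g(x,\cdot)$ onto the Hermite polynomials of degree $n$. These operations are globally defined, because the changes of chart are isometries.

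\begin{lem}\label{lem:velocity}
Let $g$ be a bounded function on $T\mathcal X$ that is supported over a compact subset of $\mathcal X$ and has bounded weak gradient $\nabla g$. Then for all $n\ge0$ and $L\ge1$,
\[
 \norm{\nabla g_n}\le C_n\bigl(L\norm{Xg}+L^{-1}\norm{\nabla g}\bigr).
\]
\end{lem}

This is proved in Appendix~\ref{sct:appendix}. The next lemma removes the singular set at an arbitrarily small cost in the same norm.

\begin{lem}\label{lem:cutoff}
For every $\kappa>0$ there is $s_0>0$ with the following property. For each $L\ge1$ there is a function $\chi:T\mathcal X\to[0,1]$, with bounded weak gradient, that vanishes over $\{r\le s_0/L\}$ and satisfies
\[
 \norm{1-\chi}+L\norm{X\chi}+L^{-1}\norm{\nabla\chi}\le\kappa .
\]
\end{lem}

\begin{proof}
Let $c(t)$ be the maximal unit speed geodesic that starts at $x$ in the direction of $v$, and put
\[
 \rho(x,v)=\inf_t\bigl(\abs t/L+L\,r(c(t))\bigr).
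\]
Clearly $\rho\le Lr$, and $\rho$ is $L^{-1}$-Lipschitz along unit speed orbits.

Next we show that $\abs{\nabla\rho}\le3L$. Displace $x$ by a small vector $y$, keeping $v$ fixed in a chart, and let $t$ be in the domain of $c$. By flatness, the new geodesic exists and stays within $\abs y$ of $c$ for as long as $r(c)\ge2\abs y$. If this holds between the times $0$ and $t$, use the time $t$ in the infimum. Otherwise use the first time at which $r(c)=2\abs y$. In both cases
\[
 \rho(x+y,v)\le\abs t/L+L\,r(c(t))+3L\abs y .
\]
Taking the infimum over $t$ and exchanging the two points gives the Lipschitz bound.

Finally, for $0<s\le1$ we have, uniformly in $L$,
\begin{equation}\label{eq:rho}
 \operatorname{meas}\{\rho<s\}\le Cs^2 .
\end{equation}
Indeed, almost every geodesic is complete. If $\rho<s$, then $r(c(t))<s/L$ for some $\abs t<sL$. So during the interval $[-2sL,2sL]$, the geodesic spends at least the time $2s/L$ in $\{r<2s/L\}$. Invariance of the measure and~\eqref{eq:codim} give
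\[
 \frac{2s}L\operatorname{meas}\{\rho<s\}\le4sL\cdot C\Bigl(\frac{2s}L\Bigr)^2,
\]
which is~\eqref{eq:rho}.

Let $\vartheta(s)$ equal $0$ for $s\le s_0$ and $1$ for $s\ge\sqrt{s_0}$, and let it be affine in $\log s$ in between. Put $\chi=\vartheta(\rho)$. By~\eqref{eq:rho}, $\norm{1-\chi}^2\le Cs_0$. Since $\abs v$ is independent of the direction of $v$, the two Lipschitz bounds give
\[
 L^2\norm{X\chi}^2+L^{-2}\norm{\nabla\chi}^2\le\frac{C}{\log^2s_0}\int_{\{s_0\le\rho\le\sqrt{s_0}\}}\rho^{-2}\le\frac C{\abs{\log s_0}} .
\]
In the last step we applied~\eqref{eq:rho} to each dyadic range of $\rho$. It remains to take $s_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:billiard}]
Let $u$ be invariant, with $\abs u\le1$, and lift it to $T\mathcal X$. Then $Xu=0$ in the sense of distributions. Fix a smooth radial probability density supported in the unit ball. Over $\{r>s\}$, let $u^s$ be the convolution of $u$ in $x$ with this density at scale $s$. The convolution is taken at fixed $v$, in the flat coordinates given by $\exp_x$. We have
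\[
 Xu^s=0,\qquad\abs{u^s}\le1,\qquad s\abs{\nabla u^s}\le C .
\]
If $x$ is a Lebesgue point of $u(\cdot,v)$, then $u^s\to u$ and $s\nabla u^s\to0$ at $(x,v)$ as $s\to0$. By bounded convergence, $u^s-u$ and $s\nabla u^s$ tend to zero in $L^2$ over $\{r>s\}$.

Fix $\kappa$, take $s_0$ and $\chi$ from Lemma~\ref{lem:cutoff}, and put $g=\chi u^s$ with $s=s_0/(2L)$. Then $Xg=u^sX\chi$ and $\nabla g=u^s\nabla\chi+\chi\nabla u^s$. As $L\to\infty$ with $\kappa$ fixed,
\[
 \norm{g-u}\le\kappa+o(1),\qquad L\norm{Xg}+L^{-1}\norm{\nabla g}\le\kappa+o(1).
\]
By Lemma~\ref{lem:velocity}, $\norm{\nabla g_n}\le C_n\kappa+o(1)$. As $\kappa$ is arbitrary, $u_n$ is an $L^2$ limit of functions whose gradients tend to zero in $L^2$. Hence $\nabla u_n=0$ for every $n$, and $u$ is independent of $x$ in each connected chart.

Since the interior of $D$ is connected, $u=u(v)$ on $D$. In a chart that crosses a face with reflection $A$, the lifted function equals $u(v)$ on one side and $u(Av)$ on the other. So $u\circ A=u$ almost everywhere for each generator $A$, and by continuity in $L^2$ for every $A\in\Gamma$.
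\end{proof}

\subsection{The pressure in a polyhedral chamber}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix $Q$ and $i$, and choose $a$ so that $Q\in[a,1-a]$. Apply Theorem~\ref{thm:billiard} to $\D_i(Q)$. By~\eqref{eq:virial}, for almost every $(q,v)$,
\[
 \lim_{t\to\infty}\frac{I^0(t)}t=\frac{\ell}{\abs{\D_i(Q)}}\,v\cdot Bv,\qquad B=\int_\Gamma A^{-1}\e\otimes A^{-1}\e\,dA .
\]
The matrix $B$ is symmetric, has trace one, and commutes with $\Gamma$. Its range lies in $\Lambda_i$, because $\Gamma$ preserves $\Lambda_i$. Since $B$ commutes with the generating reflections, every normal to the chamber, including $\e$, is an eigenvector of $B$. Each normal thus lies in the eigenspace containing $\e$ or is orthogonal to it. By the minimality of $\Lambda_i$, this eigenspace contains $\Lambda_i$. Hence $B=\Pi_i/k_i$, which is~\eqref{eq:pressure}.
\end{proof}

\subsection{Equipartition}

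We use two facts about reflection groups. First, an infinite irreducible closed subgroup of $O(k)$ generated by reflections is all of $O(k)$~\cite{EP77}. Second, in a finite irreducible reflection group of rank at least three, a product of two reflections has order at most five. This follows from the classification~\cite[Chapters~1--2]{Hum90}, since any two reflections lie in a parabolic subgroup of rank two.

\begin{proof}[Proof of Theorem~\ref{thm:equil}]
In the coordinates $(\sqrt MQ,q_{i,j})$, the configuration space is a polyhedron in $\R^{dN+1}$ with connected interior. Its normals are of three kinds:
\begin{itemize}
\item a normal to a fixed wall, placed in the coordinates of one particle;
\item the vectors $\mathbf n_{i,j}$, with entry $-M^{-1/2}$ for the piston and $\e$ for particle $(i,j)$;
\item possibly the coordinate vector $\e_0$ of the piston.
\end{itemize}
Each normal lies in $\Lambda_*=\R\e_0\oplus\Lambda_1^{n_1}\oplus\Lambda_2^{n_2}$ or is orthogonal to it. The dimension of $\Lambda_*$ is $k_*\ge3$. Let $\Gamma_*$ be the closed group generated by the reflections along the normals in $\Lambda_*$.

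We show that $\Gamma_*$ acts irreducibly on $\Lambda_*$. Each of these normals lies in any given invariant subspace or is orthogonal to it. No two of the $\mathbf n_{i,j}$ are orthogonal. So, after passing to the complement if necessary, the subspace contains all of them. By the minimality of $\Lambda_i$, every normal to a fixed wall that lies in $\Lambda_i$ is joined to $\e$ by a chain of normals in which consecutive ones are not orthogonal. Thus the subspace contains these normals too, for every particle. They span $\Lambda_i$, because the normals to a bounded chamber span $\R^d$, and the vanishing of their area-weighted sum expresses the normal to the piston through the others. Finally the subspace contains $\e_0$, so it equals $\Lambda_*$.

The angle between two of the $\mathbf n_{i,j}$ has cosine $1/(M+1)$. This lies strictly between $0$ and $\cos(2\pi/5)$, so the product of the two reflections has order greater than five. Hence $\Gamma_*$ is infinite, and $\Gamma_*=O(\Lambda_*)$.

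Now apply Theorem~\ref{thm:billiard}. The time average of a function of the positions and of the $\Lambda_*$-component of the velocity is obtained by taking the positions uniform in the configuration space, and this component uniform on the sphere of radius $\sqrt{2\mathcal H}$. All the assertions follow.
\end{proof}

\appendix

\section{A velocity averaging inequality on flat manifolds}\label{sct:appendix}

Here we prove Lemma~\ref{lem:velocity}. In Euclidean space, inequalities of this kind are the velocity averaging lemmas of~\cite{GLPS88}. The recursion below is a Gaussian version of the Guillemin--Kazhdan estimates for spherical harmonics, as developed in~\cite{PSU15}.

Let $\mathcal H_l$ be the space of Hermite polynomials of degree $l$. In a chart, write $\partial_i=\partial/\partial x_i$, $a_i=\partial/\partial v_i$ and $a_i^*=v_i-a_i$. Then $[a_i,a_j^*]=\delta_{ij}$, and $\sum a_i^*a_i=l$ on $\mathcal H_l$. We have $X=X_++X_-$, where
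\[
 X_+=\sum_ia_i^*\partial_i,\qquad X_-=\sum_ia_i\partial_i .
\]
These operators do not depend on the chart. They raise and lower the degree by one.

Let $f$ be a smooth, compactly supported section with values in $\mathcal H_l$. Using the Gaussian inner product in each fiber, we find
\[
 \abs{X_+f}^2=\abs{\nabla f}^2+\sum_{i,j}\langle a_j\partial_if,a_i\partial_jf\rangle,\qquad
 \abs{X_-f}^2=\sum_{i,j}\langle a_i\partial_if,a_j\partial_jf\rangle .
\]
The difference of the two sums is the divergence of the globally defined vector field with components
\[
 \sum_j\bigl(\langle a_jf,a_i\partial_jf\rangle-\langle a_if,a_j\partial_jf\rangle\bigr).
\]
Integrating over $\mathcal X$ gives
\begin{equation}\label{eq:pestov}
 \norm{X_+f}^2=\norm{\nabla f}^2+\norm{X_-f}^2 .
\end{equation}
The map $(f_i)\mapsto\sum a_i^*f_i$ from $\mathcal H_l^d$ to $\mathcal H_{l+1}$ has norm $\sqrt{l+1}$, as its adjoint is $F\mapsto(a_iF)$. Combining this with~\eqref{eq:pestov},
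\begin{equation}\label{eq:beurling}
 \norm{\nabla f}^2\le\norm{X_+f}^2\le(l+1)\norm{\nabla f}^2,\qquad\norm{X_-f}^2\le\frac l{l+1}\norm{X_+f}^2 .
\end{equation}
By density, these inequalities hold for $f=g_l$.

Put $b_l=\norm{X_+g_l}$. Since $(Xg)_{l+1}=X_+g_l+X_-g_{l+2}$,
\[
 b_l\le\norm{(Xg)_{l+1}}+\sqrt{\frac{l+2}{l+3}}\;b_{l+2}.
\]
Iterating $J$ times from $l=n$ gives
\[
 b_n\le\sum_{j=0}^{J-1}c_j\norm{(Xg)_{n+2j+1}}+c_Jb_{n+2J},\qquad c_j=\prod_{s=1}^j\sqrt{\frac{n+2s}{n+2s+1}} .
\]
The inequality $(x/(x+1))^2\le x/(x+2)$ shows that $c_j^4\le(n+2)/(n+2j+2)$. By the Cauchy--Schwarz inequality and~\eqref{eq:beurling},
\[
 \norm{\nabla g_n}\le b_n\le C_nJ^{1/4}\bigl(\norm{Xg}+\norm{\nabla g_{n+2J}}\bigr).
\]
The interval $[L^4,3L^4]$ contains at least $L^4$ integers, and $\sum_l\norm{\nabla g_l}^2=\norm{\nabla g}^2$. So we can choose $J$ in this interval with $\norm{\nabla g_{n+2J}}\le L^{-2}\norm{\nabla g}$. This proves the lemma.\qed

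\end{document}
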